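\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
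\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Strat}{Strat}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}


\begin{document}
\title[Mod $p$ representations of dimension one]{Mod $p$ representations of $\GL_2(\bZ_p)$ of Gelfand--Kirillov dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the admissible smooth mod~$p$ representations of Gelfand--Kirillov dimension one of any compact $p$-adic Lie group with Lie algebra $\mathfrak{sl}_2(\bQ_p)$, up to finite-dimensional representations. Their duals localize on $\bP^1(\bQ_p)$, and they correspond to stratified modules over $k((X))$ that are equivariant for a Borel subgroup. For $\GL_2(\bZ_p)$ with a fixed central character the simple objects are parametrized by $\bZ_p/\bZ$. Over $\overline{\bF}_p$ the representations of the inertia group of~$\bQ_p$, of all dimensions, form a full subcategory, and the characters of inertia are the torsion points of $\bZ_p/\bZ$. The results hold for every prime~$p$, and we assume neither an action of $\GL_2(\bQ_p)$ nor a lift to characteristic zero.
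\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}
Let $k$ be a field of characteristic $p>0$, let $K=\GL_2(\bZ_p)$, and let $Z_1=1+p\bZ_p$ be the pro-$p$ part of its centre.
This paper is about the smallest infinite-dimensional admissible smooth $k$-representations of $K/Z_1$ and of its open subgroups.
These are the representations of Gelfand--Kirillov dimension one, whose invariants under the $n$-th congruence subgroup grow like~$p^n$.
They are the ones that occur in the Langlands programme: an admissible representation of $\GL_2(\bQ_p)$ with a central character has finite length if and only if it has dimension at most one \cite[Corollary~1.4]{Tim}.
Examples are provided by induction from the Borel subgroup and by Colmez's theory of $(\varphi,\Gamma)$-modules \cite{Col}.
We solve the problem of finding all such representations, up to finite-dimensional ones.

Let $H$ be a compact $p$-adic Lie group with Lie algebra $\fg=\mathfrak{sl}_2(\bQ_p)$, such as $K/Z_1$.
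Duality identifies admissible smooth representations with finitely generated $k[[H]]$-modules, and we work with the latter.
We write $\mC(H)$ for the quotient of the category of finitely generated $k[[H]]$-modules of Gelfand--Kirillov (or canonical) dimension at most one by the Serre subcategory of modules that are finite-dimensional over~$k$.

To describe $\mC(H)$, put $E=k((X))$ and $E_n=k((X^{p^n}))$.
A \emph{stratified module} is a finite-dimensional $E$-vector space~$D$ with a chain
\[
D=D_0\supset D_1\supset D_2\supset\cdots
\]
in which $D_n$ is an $E_n$-subspace and $E\otimes_{E_n}D_n\to D$ is an isomorphism.
The group~$H$ acts on $\bP^1=\bP^1(\bQ_p)$ through $\Ad:H\to\PGL_2(\bQ_p)$, with finitely many orbits.
The stabilizer $H_x$ of a point~$x$ acts on the tangent line at~$x$ by a character $\alpha:H_x\to\bZ_p^\times$, and we let it act on~$E$ by $b(1+X)=(1+X)^{\alpha(b)}$.
Let $\Strat(H_x)$ be the category of stratified modules with a continuous semilinear action of~$H_x$ that preserves every~$D_n$.

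\begin{thm}\label{main}
Let $x_1,\dots,x_l$ be representatives for the $H$-orbits on~$\bP^1$. There is a $k$-linear equivalence of categories
\[
\mC(H)\;\cong\;\Strat(H_{x_1})\times\cdots\times\Strat(H_{x_l}).
\]
In particular, $\mC(K/Z_1)\cong\Strat(B(\bZ_p)/Z_1)$, where $B(\bZ_p)\subset K$ is a Borel subgroup.
\end{thm}

The simple objects of the right-hand side are easy to list (Proposition~\ref{simple}): they are built from formal powers $X^s$ with $s\in\bZ_p$.
Write $\Iw\subset K$ for the Iwahori subgroup.

\begin{corollary}\label{uniserial}
\leavevmode
\begin{enumerate}
\item The isomorphism classes of simple objects of $\mC(K/Z_1)$ with a given central character are in bijection with $\bZ_p/\bZ$.
\item Every admissible smooth representation of $\Iw/Z_1$ of Gelfand--Kirillov dimension one has a finite filtration whose graded pieces are finite-dimensional or uniserial. The dual of each infinite-dimensional piece is free of rank one over the Iwasawa algebra of the upper or of the lower unipotent subgroup of~$\Iw$.
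\end{enumerate}
\end{corollary}

Thus there are uncountably many simple objects, even for $k=\bF_p$.
The next corollary locates the Galois representations inside $\mC(K/Z_1)$. It can be read as a mod~$p$ inertial Langlands correspondence in which the Galois side is allowed to have any dimension.

\begin{corollary}\label{inertia}
Let $k=\overline{\bF}_p$ and fix a central character~$\zeta$. There is an exact and fully faithful functor from the category of finite-dimensional continuous $k$-representations of the inertia group $I_{\bQ_p}$ to the category of objects of $\mC(K/Z_1)$ with central character~$\zeta$. It identifies the characters of $I_{\bQ_p}$ with the simple objects whose parameter is a torsion point of $\bZ_p/\bZ$.
\end{corollary}

The closest earlier results concern representations that extend to $\GL_2(\bQ_p)$.
Morra \cite{Mor} and Pa{\v s}k{\=u}nas \cite{Pas} showed that the Iwahori restrictions of the irreducible ones are built from uniserial modules.
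For generic weights and $p>3$, Dotto \cite{Dot} computed the morphisms between these uniserial modules and between their quotients by finite-dimensional subspaces, using among other things the $p$-adic digits of the dimensions of certain submodules. He deduced that the restriction of a generic Banach space representation to a parahoric subgroup detects the restriction to inertia of its two-dimensional Galois parameter.
Colmez \cite{Col} attached an equivariant sheaf on~$\bP^1$ to an \'etale $(\varphi,\Gamma)$-module~$D$ of any rank. Such a module is stratified by $D_n=\varphi^n(D)$, and the functor from right to left in Theorem~\ref{main} extends his construction to modules with no Frobenius and with a nontrivial action of the unipotent radical.

Less is known about arbitrary Iwasawa modules.
Timmins \cite{Tim} proved that dimension one does not occur for split semisimple groups over a proper extension of~$\bQ_p$.
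Dospinescu, Pa{\v s}k{\=u}nas and Schraen \cite{DPS}, Sorgdrager \cite{Sor} and Zhao \cite{Zha} bound or compute the dimension of a representation from an infinitesimal character in characteristic zero, or from a Casimir condition on the associated graded module.
Our main step goes in the opposite direction. Theorem~\ref{localization} shows that the dimension alone forces a module to localize on~$\bP^1$, and forces its characteristic variety to consist of $\bF_p$-rational nilpotent lines.
The difficulty is that $k[[H]]$ has no Casimir element. We construct a substitute for it with values in the period ring of Fargues and Fontaine \cite{FF}.

Several of our tools are borrowed.
Stratified modules go back to Gieseker and Katz \cite{Gie}, and their structure over $k((X))$ is due to Matzat and van der Put \cite{MvdP}.
We microlocalize as in \cite{Tim}, and the Riemann sums of Section~\ref{riemannsection} are modelled on those of~\cite{Col}.
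Proposition~\ref{resbound} is a variant of the Tate--Sen estimate for normalized traces \cite{Sen}.
The asymptotic behaviour of $g^{p^n}-1$ has been exploited in characteristic~$p$ in \cite{AWZ} and \cite{BR}, and the logarithmic gain in \eqref{loggain} is of the kind used by Arsovski \cite{Ars}.

\subsection{Notation and conventions.}
We write $v$ for the $X$-adic valuation on~$E$, and we put $\mO=k[[X]]$ and $t=1+X$.
For $a\in\bZ_p^\times$ we let $\sigma_a$ be the automorphism $t\mapsto t^a$ of~$E$, and $\bar a\in\bF_p^\times$ the reduction of~$a$.
Note that $v(t^z-1)=|z|^{-1}$ for $z\in\bZ_p$.

A \emph{valued space} is a $k$-vector space~$V$ with a function $w:V\to\bZ\cup\{\infty\}$ that comes from an exhaustive, separated and complete decreasing filtration by subspaces $V^{\geq i}$.
For a $k$-linear map~$T$ we put $w(T)=\inf_{z\neq0}(w(Tz)-w(z))$, and we write $w(T\mid V')$ for the valuation of its restriction to a subspace~$V'$.
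We call $T$ \emph{bounded} if $w(T)>-\infty$. Convergence and continuity of families of operators always refer to this valuation.
Two valuations are \emph{equivalent} if their difference is bounded.
A \emph{norm} on a finite-dimensional $E_n$-space is a valuation with $w(fz)=v(f)+w(z)$ for $f\in E_n$.
All norms on a given space are equivalent, and every flag of subspaces has an adapted orthogonal basis.

A \emph{spectral measure} on a profinite set~$\mathcal Y$ is a homomorphism $U\mapsto\Res_U$ from the Boolean algebra of compact open subsets of~$\mathcal Y$ to a Boolean algebra of commuting bounded idempotents on a valued space~$V$. We write $V(U)$ for the image of $\Res_U$. The \emph{support} is the set of points all of whose compact open neighbourhoods~$U$ satisfy $\Res_U\neq0$.

We fix an $H$-stable lattice $\fg_0\subset\fg$ that is spanned by nilpotent elements, for example the span of the $H$-orbits of three linearly independent nilpotent elements.
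After multiplying it by a power of~$p$ we may assume that $[\fg_0,\fg_0]\subset p^2\fg_0$ and that $G=\exp(\fg_0)$ is an open normal uniform subgroup of~$H$ \cite{DDMS}.
We put $G_n=\exp(p^n\fg_0)$, and $\Lambda=k[[G]]$ with maximal ideal~$\fm$.
The graded ring of~$\Lambda$ is the polynomial ring $S=\Sym(k\otimes\fg_0)$, in which $\exp(y)-1$ has symbol the reduction~$\bar y$.
The characteristic variety $\Ch(M)\subset\Proj S$ of a finitely generated module~$M$ is the support of $\gr M$ for any good filtration. The module has dimension at most one if and only if $\Ch(M)$ is finite.
Finally, $\fb_x\subset\fg$ is the Borel subalgebra that fixes $x\in\bP^1$.

\section{Stratified modules.}

\subsection{Preliminaries.}
We start with two estimates for operators that are only assumed to be $k$-linear.

\begin{lemma}\label{flag}
Let $V$ be a normed $E_n$-space of dimension~$d$, and let $T$ be a $k$-linear operator that preserves a complete flag of $E_n$-subspaces. Let $a,b\geq0$. Assume that $w(T)\geq-b$, and that on each graded line $w(T^j)\geq ja-b$ for all $j\geq0$. Then, for all $j\geq 0$,
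\[
w(T^j)\geq(j-d+1)a-(2d-1)b.
\]
\end{lemma}
\begin{proof}
An adapted orthogonal basis splits $V$ into lines, for which $T$ is block triangular. Each block of $T^j$ is a sum of products of $q\leq d-1$ off-diagonal blocks and $q+1$ powers of diagonal blocks, whose exponents add up to $j-q$.
\end{proof}

\begin{lemma}\label{pigeonhole}
Let $V$ be a normed $E_n$-space of dimension $d\geq1$, and let $\tau$ be a $k$-linear operator with $w(\tau-1)>0$. Then $w(\tau^{p^j}-1)\geq\lfloor p^j/d\rfloor p^n$.
\end{lemma}
\begin{proof}
The finite values of~$w$ lie in at most $d$ classes modulo~$p^n$, and $\tau-1$ strictly increases~$w$. Hence $w((\tau-1)^d)\geq p^n$. Now use $\tau^{p^j}-1=(\tau-1)^{p^j}$.
\end{proof}

\subsection{Simple objects.}
A morphism of stratified modules is an $E$-linear map that sends $D_n$ to $D'_n$ for all~$n$. By faithful flatness these form an abelian category, on which the functors $D\mapsto D_n$ are exact. The \emph{rank} of~$D$ is its dimension over~$E$.
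The category $\Strat(B)$ makes sense for any profinite group~$B$ with a continuous character $\alpha:B\to\bZ_p^\times$.

For $s\in\bZ_p$ let $L_s$ be the $E$-line with a basis vector denoted $X^s$. Define
\[
(L_s)_n=E_n\cdot X^{-j}X^s\quad(j\in\bZ,\ j\equiv s\bmod p^n),\qquad
\sigma_a(X^s)=\Bigl(\frac{\sigma_a(X)}{\bar aX}\Bigr)^{s}X^s.
\]
This is an object of $\Strat(\bZ_p^\times)$, and hence of $\Strat(B)$. We have $L_s\otimes L_{s'}=L_{s+s'}$, and $X^{s+1}\mapsto X\cdot X^s$ defines an isomorphism $L_{s+1}\otimes\bar\alpha\cong L_s$.
Apart from the group action, the next result is in \cite{MvdP} for algebraically closed~$k$.

\begin{pp}\label{simple}
The simple objects of $\Strat(B)$ are the modules $L_s\otimes_kW$, where $s\in\bZ_p$ and $W$ is an irreducible smooth $k$-representation of~$B$. We have $L_s\otimes W\cong L_{s'}\otimes W'$ if and only if $s'-s$ is an integer and $W'\cong W\otimes\bar\alpha^{s'-s}$.
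\end{pp}
\begin{proof}
We first ignore the action of~$B$. A morphism $L_s\to L_{s'}$ sends $X^s$ to $fX^{s'}$, where every exponent occurring in~$f$ is congruent to $s-s'$ modulo all powers of~$p$. So $\Hom(L_s,L_{s'})$ is one-dimensional over~$k$ if $s-s'\in\bZ$, and it vanishes otherwise.

Let $D\neq0$ be a stratified module and $D^+\subset D$ an $\mO$-lattice. The closed subspace $D_{n,j}=D^+\cap X^jD_n$ depends only on $j$ modulo~$p^n$, and it contains $D_{n+1,j}$. For every~$n$ some $D_{n,j}$ is not contained in $XD^+$. By compactness there is $s\in\bZ_p$ such that $D_{n,s}\not\subset XD^+$ for all~$n$. The images of the $D_{n,s}$ in the finite-dimensional space $D^+/XD^+$ share a nonzero vector. Since $D^+$ is linearly compact, this vector lifts to some $z\in\bigcap_nD_{n,s}$. Then $X^s\mapsto z$ is a nonzero morphism $L_s\to D$.

Now let $D\in\Strat(B)$ be nonzero, choose such an~$s$, and let $W$ be the space of morphisms of stratified modules $L_s\to D$. As $L_s$ is simple with endomorphism ring~$k$, every stratified submodule of $L_s\otimes_kW$ has the form $L_s\otimes_kW'$. So the evaluation map $L_s\otimes_kW\to D$ is injective. Thus $W$ is finite-dimensional, and $B$ acts continuously on it by conjugation. All the assertions follow.
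\end{proof}

\subsection{The projections.}
A stratified module decomposes as $D=\bigoplus_{i\bmod p^n}t^iD_n$. We write $\Res_{i+p^n\bZ_p}$ for the projection onto $t^iD_n$. These projections define a spectral measure on~$\bZ_p$.
An action of~$\bZ_p$ bounds them, and it will be important that the bound is linear in the rank.

\begin{pp}\label{resbound}
Let $a\in\bZ_p^\times$ satisfy $|a-1|=p^{-r}$ with $r\geq2$. Let $D$ be a normed stratified module of rank~$d$. Assume that $\bZ_p$ acts continuously on~$D$, preserving the~$D_n$, and that a generator~$\gamma$ acts by a $\sigma_a$-semilinear isometry. Then for all $i$ and~$n$
\[
w(\Res_{i+p^n\bZ_p})\geq-2dp^{n+r}.
\]
\end{pp}
\begin{proof}
Since $t$ is an isometry we may take $i=0$. It then suffices to prove that the projection of $D_l=\bigoplus_{j=0}^{p-1}t^{jp^l}D_{l+1}$ onto $D_{l+1}$ has valuation at least $-(2d-1)p^{l+r}$.
Put $q=t^{(a-1)p^l}\in E_{l+1}$ and consider the operator
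\[
T=(q-1)^{-1}(\gamma-1)
\]
on~$D_l$. It satisfies $w(T)\geq-p^{l+r}$, and for $z\in D_{l+1}$ we have
\begin{equation}\label{Tformula}
T(t^{jp^l}z)=t^{jp^l}\Bigl(\frac{q^j-1}{q-1}\,z+\frac{q^j}{q-1}(\gamma-1)z\Bigr).
\end{equation}
In particular $T$ preserves each summand.

Suppose first that $D=L_s$. Since $\sigma_a(X)/X\equiv1$ modulo $X^{p^r-1}$, we have
\[
w(\gamma-1\mid D_{l+1})\geq p^{l+1}(p^r-1)>p^{l+r}.
\]
By \eqref{Tformula}, $T-j$ has positive valuation on the $j$-th summand. The projections onto the summands have valuation at least $-p^{l+1}$, as they do on~$E_l$. Hence all powers of~$T$ have valuation at least $-p^{l+1}$.

In general, Proposition~\ref{simple} provides a $\gamma$-stable flag of stratified submodules whose graded pieces have the form~$L_s$. We apply Lemma~\ref{flag} twice. On~$D_l$ it shows that all powers of~$T$ have valuation at least $-(2d-1)p^{l+r}$. On $t^{jp^l}D_{l+1}$ it shows that $T-j$ is topologically nilpotent. By the second fact, $(1-T^{p-1})^{p^c}$ converges to the projection onto $D_{l+1}$ as $c\to\infty$. By the first, the limit satisfies the required bound.
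\end{proof}

\subsection{Riemann sums.}\label{riemannsection}
Let $D$ be a normed stratified module such that
\begin{equation}\label{bounded}
w(\Res_{i+p^n\bZ_p})\geq-Cp^n\quad\text{for some constant $C$ and all $i,n$.}
\end{equation}
For operators $T,T'$ on~$D$, which may depend on~$n$ and on other parameters, we write $T\equiv_nT'$ if there is $c>0$ such that $w(T-T'\mid D_n)\geq cp^{2n}$ for all large~$n$, uniformly in the parameters.
This relation is preserved by composition on the left with uniformly bounded operators, and on the right with uniformly bounded operators that preserve~$D_n$.

\begin{lemma}\label{riemann}
Let $(T_i)_{i\in\bZ_p}$ be bounded operators such that $T_it^\delta\equiv_nT_{i+\delta}$ for $i\in\bZ_p$ and $\delta\in p^n\bZ_p$. There is a unique bounded operator~$T$ such that $Tt^i\equiv_nT_i$ for $i\in\bZ_p$. It is the limit of
\[
R_n=\sum_{0\leq i<p^n}T_i\Res_{p^n\bZ_p}t^{-i},
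\]
and the convergence is uniform in any parameters in which the hypothesis is uniform.
\end{lemma}
\begin{proof}
The hypothesis gives $R_nt^i\equiv_nT_i$ for $i\in\bZ_p$. So for some $c>0$ and all large~$n$, the operator $R_{n+1}-R_n$ has valuation at least $cp^{2n}$ on each $t^iD_{n+1}$. By \eqref{bounded} it has valuation at least $cp^{2n}-Cp^{n+1}$ on~$D$. Hence $R_n$ has a limit~$T$, and $w(T-R_n)\geq cp^{2n}/2$ for large~$n$. This proves existence. The difference of two solutions has valuation at least $c'p^{2n}-Cp^n$ for some $c'>0$ and all large~$n$, so it is zero.
\end{proof}

\section{Localization on the projective line.}

\subsection{Saturated modules.}
We first give a concrete model for $\mC(H)$.

\begin{defn}
A \emph{saturated $G$-module} is a valued space~$V$ with an action of~$G$ such that:
\begin{enumerate}
\item $w(g-1)\geq1$ for all $g\in G$, so that $\Lambda$ acts on~$V$ and $S$ acts on $\gr V$;
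\item the homogeneous components of $\gr V$ are finite-dimensional, and some homogeneous $s\in S$ of positive degree acts bijectively on $\gr V$.
\end{enumerate}
A \emph{saturated $H$-module} is a saturated $G$-module with an extension of the action to~$H$ by bounded operators. Morphisms are bounded equivariant maps. A \emph{lattice} in~$V$ is a $\Lambda$-submodule lying between two of the $V^{\geq i}$.
\end{defn}

The module $\gr V^{\geq0}$ is finite over $k[s]$, and $\gr V=(\gr V^{\geq0})[1/s]$. So all lattices are finitely generated over~$\Lambda$, and they have the same finite characteristic variety $\Ch(V)$. A homogeneous element of~$S$ acts bijectively on $\gr V$ if and only if it vanishes nowhere on $\Ch(V)$, and it acts nilpotently if it vanishes on all of $\Ch(V)$. A saturated $H$-module has the $H$-stable lattice $\sum_{h\in H/G}hV^{\geq0}$.

\begin{pp}\label{saturation}
Passing to an $H$-stable lattice is an equivalence from saturated $H$-modules to $\mC(H)$. Every saturated $G$-module is canonically a direct sum $\bigoplus_{P\in\Ch(V)}V_P$ of saturated $G$-modules with $\Ch(V_P)=\{P\}$, and morphisms respect this decomposition.
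\end{pp}
\begin{proof}
Assume first that $H=G$. Given $V$ and~$V'$, choose $s\in S$ homogeneous of degree $\delta>0$ and vanishing nowhere on $\Ch(V)\cup\Ch(V')$, and lift it to $\sigma\in\fm^\delta$. On both spaces $\sigma$ is bijective and raises valuations by exactly~$\delta$. In particular they have no nonzero finite-dimensional submodules.
A morphism in $\mC(G)$ is therefore represented by a $\Lambda$-linear map $f:V^{\geq i}\to V'^{\geq0}$, and $f$ has a unique extension to~$V$ that commutes with~$\sigma$. This extension is bounded. For $g\in G$, the commutativity of~$S$ gives
\[
[\sigma^{p^n},g]=\ad(\sigma)^{p^n}(g)\in\fm^{p^n(\delta+1)},
\]
so $\sigma^{-p^n}g\sigma^{p^n}$ converges to~$g$ on $V$ and on~$V'$. For fixed $z\in V$ and large~$n$ we have $f(\sigma^{-p^n}g\sigma^{p^n}z)=\sigma^{-p^n}g\sigma^{p^n}f(z)$. Hence $f$ is $G$-linear, and the functor is fully faithful.

Let $M$ be a finitely generated module with $\Ch(M)$ finite. For $P\in\Ch(M)$ choose a homogeneous $s_P\in S$ of positive degree that vanishes at all the other points of $\Ch(M)$ but not at~$P$. The microlocalization $M_P$ of~$M$ at~$s_P$ is a complete filtered $\Lambda$-module with $\gr M_P=(\gr M)[1/s_P]$ \cite[Chapter~IV]{LvO}, so it is saturated. The map $M\to\bigoplus_PM_P$ is bijective on graded pieces of large degree, so it identifies $M$ with a lattice in the category $\mC(G)$. This proves essential surjectivity and the existence of the decomposition. There is no nonzero morphism $V_P\to V'_{P'}$ if $P\neq P'$, because the image of a lattice would have empty characteristic variety.

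For general~$H$, let $M$ be a $k[[H]]$-module of dimension at most one and $V$ the associated saturated $G$-module. Each $h\in H$ is an isomorphism from~$M$ to a twist of~$M$ by an automorphism of~$G$, so it induces a unique bounded operator on~$V$. By uniqueness these operators form an action of~$H$, and $H$-linear morphisms extend to $H$-linear maps.
\end{proof}

We will need to compare $G$ with its subgroups~$G_m$.

\begin{lemma}\label{shrink}
\leavevmode
\begin{enumerate}
\item A bounded $G_m$-linear map between saturated $G$-modules respects the decompositions in Proposition~\ref{saturation}.
\item Let $(V,w)$ be a valued space on which $H$ acts by bounded operators, and assume that it is a saturated $G_m$-module. Then $V$ is a saturated $H$-module for a valuation equivalent to~$p^mw$.
\end{enumerate}
\end{lemma}
\begin{proof}
The graded ring of $k[[G_m]]$ is the subring $S^{(m)}\subset S$ generated by the $\bar y^{p^m}$, and $\Proj S\to\Proj S^{(m)}$ is a homeomorphism. So if $(V,w)$ is a saturated $G$-module then $(V,\lfloor w/p^m\rfloor)$ is a saturated $G_m$-module, with the corresponding characteristic variety. Now (1) follows from Proposition~\ref{saturation} for~$G_m$. For~(2), let $V'$ be the saturated $H$-module attached to an $H$-stable lattice in~$V$. Proposition~\ref{saturation}, with $G_m$ in the role of~$G$, gives an $H$-linear isomorphism $(V,w)\cong(V',\lfloor w'/p^m\rfloor)$.
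\end{proof}

\subsubsection{Discs.}\label{discs}
Let $x\in\bP^1$. Since $\fg_0$ is spanned by nilpotent elements, we can choose a nilpotent $e\in\fg_0$ that generates $\fg_0/(\fg_0\cap\fb_x)\cong\bZ_p$. Put $u(z)=\exp(ze)$, and choose the coordinate on~$\bP^1$ in which $x=0$ and $u(z)$ is translation by~$z$.
Together with a basis of $\fg_0\cap\fb_x$, the element~$e$ forms a basis of~$\fg_0$. Hence $G_n=u(p^n\bZ_p)(G_n\cap H_x)$. So the orbit $\Delta_x=Gx$ is the disc~$\bZ_p$, and the $G_n$-orbits in it are the cosets of $p^n\bZ_p$.

The goal of this section is the following theorem.

\begin{thm}\label{localization}
Every saturated $H$-module~$V$ carries a spectral measure on~$\bP^1$, in such a way that the following hold.
\begin{enumerate}
\item $h\Res_Uh^{-1}=\Res_{hU}$ for all $h\in H$.
\item Every bounded map $V\to V'$ that is linear for some open subgroup commutes with the $\Res_U$.
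\item With the notation of Section~\ref{discs}, letting $t$ act by $u(1)$ makes $V(\Delta_x)$ a finite-dimensional $E$-vector space, on which $w$ is equivalent to a norm.
\item Every point of $\Ch(V)$ is the $\bF_p$-point cut out by the reduction of $\fg_0\cap\fb_x$, for some $x\in\bP^1$.
\end{enumerate}
\end{thm}

\subsubsection{Outline of the argument.}
The operators $\exp(p^ny)-1$ have valuation at least of order~$p^n$, and they commute up to order~$p^{2n}$. As $n\to\infty$ they give rise to a commutative Banach algebra~$\mA$, and a point of its spectrum defines a linear map from~$\fg$ to a period ring~$\bB$. An interpolation argument shows that the restriction of this map to a Borel subalgebra satisfies an algebraicity condition. We then vary the Borel subalgebra and use the Casimir element to show that the map has rank one. This maps the spectrum to a profinite set, and the resulting idempotents of~$\mA$ turn out to be operators on~$V$.

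\subsection{The asymptotic algebra.}
Let $V$ be a saturated $G$-module. Let $\mU(V)$ be the ring of sequences $(T_n)_{n\geq0}$ of operators on~$V$ with $\inf_np^{-n}w(T_n)>-\infty$, modulo the closed ideal of sequences with $p^{-n}w(T_n)\to\infty$. It is a Banach ring for the quotient valuation
\[
\nu((T_n))=\liminf_np^{-n}w(T_n),
\]
and the class of a sequence does not depend on any finite number of its terms.
The constant sequences embed the ring of bounded operators in $\mU(V)$. The shift $\phi((T_n))=(T_{n+1})$ is an automorphism with $\nu\circ\phi=p\nu$.

\begin{lemma}\label{fixed}
Every element of $\mU(V)$ fixed by~$\phi$ is the class of a constant sequence.
\end{lemma}
\begin{proof}
If $p^{-n}w(T_{n+1}-T_n)\to\infty$, then $T_n$ has a limit~$T$, and $p^{-n}w(T-T_n)\to\infty$.
\end{proof}

For $y\in\fg$ let $\langle y\rangle\in\mU(V)$ be the class of $(\exp(p^ny))_{n\gg0}$. We have $w(g-1)\geq p^n$ for $g\in G_n$, and the Campbell--Hausdorff formula shows that $\exp(p^ny)\exp(p^ny')$ and $\exp(p^n(y+y'))$ agree modulo $G_{2n-c}$ for a constant~$c$. Hence
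\[
\langle y+y'\rangle=\langle y\rangle\langle y'\rangle,\qquad
\phi\langle y\rangle=\langle py\rangle,\qquad
g\langle y\rangle g^{-1}=\langle\Ad(g)y\rangle,
\]
and $\nu(\langle y\rangle-1)\geq p^j$ for $y\in p^j\fg_0$.

If $\Ch(V)$ is a single point, let $\mA(V)$ be the bicommutant in $\mU(V)$ of the set of all $\langle y\rangle$. This is a closed commutative subring. It contains the inverse of any of its elements that is invertible in $\mU(V)$, and it is stable under $\phi$ and under conjugation by~$G$. It also contains the ring~$\kappa$ of classes of sequences of scalars. In general we put $\mA(V)=\prod_P\mA(V_P)$.

We write $\mM(\mA)$ for the Berkovich spectrum of a commutative Banach ring~$\mA$. Each of its points is represented by a homomorphism $\chi:\mA\to\Omega$ to an algebraically closed complete valued field $(\Omega,v)$ such that $v\circ\chi\geq\nu$. We call such a homomorphism an \emph{$\Omega$-point}.

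\subsection{Restriction to a Borel subalgebra.}\label{borelsection}
In Sections~\ref{borelsection} and~\ref{casimirsection} we assume that $\Ch(V)$ is a single point~$P$, and we write $\mA=\mA(V)$.
Choose a nilpotent $e\in\fg_0$ such that $\bar e$ does not vanish at~$P$. Letting $t$ act by $\exp(e)$ makes~$V$ an $E$-space of some finite dimension~$d$, on which $w$ is a norm.
Choose $h\in\fg_0$ with $[h,e]=p^re$ for some $r\geq2$. Then $\gamma=\exp(h)$ is a $\sigma_a$-semilinear isometry of~$V$, where $a=\exp(p^r)$.

We call a polynomial over a valuation ring \emph{primitive} if one of its coefficients is a unit. The point of the next proposition is that, for fixed~$n$, the valuation grows faster than the degree.

\begin{pp}\label{interpolation}
Let $m\geq16d^2p^r$ and $N=p^m$. For every $n\geq0$ there is a primitive polynomial $\sum_ic_iT^i$ over $k[[X^{p^n}]]$, of degree at most $d^2N$, such that
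\[
w\Bigl(\sum_ic_i\gamma^{ip^n}\Bigr)\geq p^n\,\frac{mN}{4}.
\]
\end{pp}
\begin{proof}
Put $\eta=\gamma^{p^n}$ and $\mu_i=\sigma_a^{ip^n}(X)/X\in\mO^\times$. We first find a polynomial with coefficients in~$\mO$. We have
\[
v(\mu_i-\mu_l)=p^{n+r}|i-l|^{-1}-1\geq p^n|i-l|^{-1}.
\]
For $j<m$, exactly $p^{m-j}(1-1/p)$ of the integers $0\leq l<N$ satisfy $|i-l|=p^{-j}$. So the polynomial $\Pi(T)=\prod_{l=0}^{N-1}(T-\mu_l)$ satisfies
\begin{equation}\label{loggain}
v(\Pi(\mu_i))\geq p^nmN/2\qquad\text{for all }i.
\end{equation}
Let $z_1,\dots,z_d$ be an orthonormal basis of~$V$. The conditions
\[
\sum_{i=0}^{d^2N}c_i\,\mu_i^j\,\eta^i(z_b)=0\qquad(0\leq j<N,\ 1\leq b\leq d)
\]
are $d^2N$ linear equations over~$E$ in $d^2N+1$ unknowns, so they have a primitive solution $(c_i)$ in~$\mO$. Put $\Theta=\sum_ic_i\eta^i$. For every $j\in\bZ$ we have
\[
\Theta(X^jz_b)=X^j\sum_ic_i\,\mu_i^j\,\eta^i(z_b).
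\]
In $\mO[T^{\pm1}]$ the monomial $T^j$ is congruent modulo~$\Pi$ to a polynomial of degree less than~$N$. By \eqref{loggain}, $w(\Theta(X^jz_b))\geq j+p^nmN/2$. The vectors $X^jz_b$ form an orthogonal topological $k$-basis of~$V$, and therefore $w(\Theta)\geq p^nmN/2$.

Next we descend the coefficients. The $\eta^i$ are semilinear for distinct automorphisms of~$E$, so they are linearly independent over~$E$. The space $\mP=\bigoplus_{i=0}^{d^2N}E\eta^i$ is normed by the valuation of operators, and it is stratified by $\mP_l=\bigoplus_iE_l\eta^i$. Conjugation by~$\gamma$ is an isometry of~$\mP$ that acts by $\sigma_a$ on the coefficients. Write $\Theta=\sum_{0\leq j<p^n}t^j\Theta_j$ with $\Theta_j\in\mP_n$. Proposition~\ref{resbound} applied to~$\mP$ gives
\[
w(\Theta_j)\geq p^nmN/2-2(d^2N+1)p^{n+r}\geq p^nmN/4.
\]
Since the $t^j$ form a basis of~$\mO$ over $k[[X^{p^n}]]$, all the $\Theta_j$ have coefficients in $k[[X^{p^n}]]$, and at least one of them is primitive.
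\end{proof}

Fix an $\Omega$-point $\chi$ of~$\mA$, and put $\varepsilon=\chi\langle e\rangle$. The element $Y=\langle e\rangle-1$ is invertible in~$\mA$, with $\nu(Y^{\pm1})=\pm1$, so $v(\varepsilon-1)=1$. Every element of~$\kappa$ is a unit times an idempotent, and $\nu\geq0$ on~$\kappa$. So $\chi(\kappa)$ is a trivially valued field, and we let $k'$ be its algebraic closure in~$\Omega$. Let $\Omega_0\subset\Omega$ be the completed algebraic closure of $k'((\varepsilon-1))$.

Let $\mA'\subset\mA$ be the closed $\kappa$-subalgebra generated by $\langle e\rangle$ and $\langle h\rangle$, and define
\[
\Sigma=\bigl\{\chi'\langle h\rangle:\ \chi'\text{ is an $\Omega$-point of }\mA',\ \chi'|_\kappa=\chi|_\kappa,\ \chi'\langle e\rangle=\varepsilon\bigr\}\subset1+\fm_\Omega.
\]
For $z\in\bZ_p$, conjugation by $t^z$ preserves~$\mA'$, fixes $\langle e\rangle$, and sends $\langle h\rangle$ to $\langle h\rangle\langle e\rangle^{-p^rz}$. So $\Sigma$ is a union of cosets of $\varepsilon^{p^r\bZ_p}$.

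\begin{pp}\label{finite}
The set $\Sigma$ is contained in~$\Omega_0$, and it is a finite union of cosets of $\varepsilon^{p^r\bZ_p}$.
\end{pp}
\begin{proof}
Fix $m$ and $N$ as in Proposition~\ref{interpolation}. As $n$ varies, the polynomials of that proposition define $\Phi\in\kappa[[Y]][T]$ of degree at most $d^2N$ with $\nu(\Phi(\langle h\rangle))\geq mN/4$. The constant terms of its coefficients generate the unit ideal of~$\kappa$. Hence $\chi(\Phi)$ is a primitive polynomial over the valuation ring of~$\Omega_0$. Let $\beta$ run over its integral roots, with multiplicity. There are at most $d^2N$ of these, they lie in~$\Omega_0$, and by Gauss's lemma
\begin{equation}\label{roots}
\sum_\beta v(\omega-\beta)=v(\chi(\Phi)(\omega))\geq mN/4\qquad\text{for all }\omega\in\Sigma.
\end{equation}
In particular $v(\omega-\beta)\geq m/(4d^2)$ for some~$\beta$. Letting $m\to\infty$ shows that $\omega\in\Omega_0$.

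Suppose that $\Sigma$ contains $J\geq2d^2$ distinct cosets. They are compact and disjoint, so there is $R>0$, independent of~$m$, such that $v(\omega-\omega')\leq R$ whenever $\omega$ and $\omega'$ lie in two different ones. Say that $\beta$ is \emph{near} a coset if $v(\omega-\beta)>R$ for some $\omega$ in that coset. Each root is near at most one of the $J$ cosets. So one of them, say $\omega_1\varepsilon^{p^r\bZ_p}$, has at most $d^2N/J$ roots near it.

For each of these roots choose $z_\beta\in\bZ_p$ maximizing $v(\omega_1\varepsilon^{p^rz}-\beta)$. By the ultrametric inequality,
\[
v(\omega_1\varepsilon^{p^rz}-\beta)\leq v(\varepsilon^{p^rz}-\varepsilon^{p^rz_\beta})=p^r|z-z_\beta|^{-1}\qquad(z\in\bZ_p).
\]
The set of $z\in\bZ_p$ such that $|z-z_\beta|>p^{-m}$ for all these~$\beta$ has Haar measure at least $1-d^2/J\geq1/2$. The integral of each function $|z-z_\beta|^{-1}$ over this set is at most~$m$. So the set contains a point~$z$ with $\sum_{\beta\text{ near}}|z-z_\beta|^{-1}\leq2md^2N/J$. Applying \eqref{roots} to $\omega_1\varepsilon^{p^rz}$ gives
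\[
mN/4\leq d^2NR+2p^rmd^2N/J.
\]
Dividing by $mN$ and letting $m\to\infty$, we find $J\leq8p^rd^2$.
\end{proof}

\subsection{The Casimir element.}\label{casimirsection}
Let $\bB$ be the Fargues--Fontaine ring of~$\Omega$, that is, the completion of $W(\mO_\Omega)[1/p,1/[\varepsilon-1]]$ for the Gauss norms $|\cdot|_\rho$ with $0<\rho<1$. Let $\varphi$ be its Frobenius. We use the following facts from \cite[Chapters~1, 2, 4 and~6]{FF}.
\begin{enumerate}
\item[(B1)] The Gauss norms are multiplicative, so $\bB$ is a domain. They satisfy $|p|_\rho=\rho$ and $|\varphi(f)|_{\rho^p}=|f|_\rho^p$.
\item[(B2)] The map $\omega\mapsto\log[\omega]$ is a $\bQ_p$-linear isomorphism $1+\fm_\Omega\to\bB^{\varphi=p}$.
\item[(B3)] For $1\neq\varepsilon'\in1+\fm_\Omega$, the element $([\varepsilon']-1)/([\varepsilon'^{1/p}]-1)$ generates the kernel of a surjection $\theta_{\varepsilon'}$ from~$\bB$ onto an untilt of~$\Omega$, and $\bB^{\varphi=p}\cap\ker\theta_{\varepsilon'}=\bQ_p\log[\varepsilon']$.
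\item[(B4)] A nonzero element of~$\bB$ has finitely many zeros of any given radius. In particular it lies in only finitely many of the ideals $\ker\theta_{\varepsilon'}$ with $v(\varepsilon'-1)=1$.
\end{enumerate}
The ring $\bB$ is an algebra over the field $F=W(k')[1/p]$.

\begin{lemma}\label{algebraic}
There is a nonzero $\Psi\in F[T]$ such that $\Psi\bigl(\theta_\varepsilon(\log[\omega])^2\bigr)=0$ for all $\omega\in\Sigma$.
\end{lemma}
\begin{proof}
By the theory of the field of norms \cite{Win}, we can identify $\Omega_0$ with the tilt of the completed algebraic closure of~$F$, in such a way that $\varepsilon$ is a compatible system $(1,\zeta_p,\zeta_{p^2},\dots)$ of primitive roots of unity. Then $\theta_\varepsilon([\omega])=\omega^\sharp$ for $\omega\in\Omega_0$. The group $\Gal(\overline F/F)$ acts on~$\Omega_0$ by $k'$-linear isometries, and it acts on~$\varepsilon$ through the cyclotomic character.

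Let $\sigma\in\Gal(\overline F/F)$ have cyclotomic character $a^{-z}$ with $z\in\bZ_p$. Such elements form an open subgroup. If $\chi'$ is as in the definition of~$\Sigma$, then it takes values in~$\Omega_0$ by Proposition~\ref{finite}. Conjugation by $\gamma^z$ fixes $\langle h\rangle$ and sends $\langle e\rangle$ to $\langle a^ze\rangle$. So the point $f\mapsto\sigma\chi'(\gamma^zf\gamma^{-z})$ of~$\mA'$ shows that $\sigma(\chi'\langle h\rangle)\in\Sigma$.

Thus the set $\{\omega^\sharp:\omega\in\Sigma\}$ is stable under an open subgroup of $\Gal(\overline F/F)$. It is finite by Proposition~\ref{finite}, because $\varepsilon^\sharp=1$. By the Ax--Sen--Tate theorem \cite{Ax}, an element of the completion of~$\overline F$ with finite Galois orbit is algebraic over~$F$. Hence the $\omega^\sharp$ are algebraic over~$F$, and so are their logarithms.
\end{proof}

\begin{pp}\label{rankone}
There is a linear form $\lambda:\fg\to\bQ_p$ such that $\chi\langle y\rangle=\varepsilon^{\lambda(y)}$ for all $y\in\fg$. It satisfies $\lambda(e)=1$ and $\lambda(\fg_0)=\bZ_p$, and
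\begin{equation}\label{valuationlambda}
v(\chi\langle y\rangle-1)=|\lambda(y)|^{-1}.
\end{equation}
\end{pp}
\begin{proof}
Define a $\bQ_p$-linear map $\ell:\fg\to\bB^{\varphi=p}$ by $\ell(y)=\log[\chi\langle y\rangle]$. Note that $\ell(e)\neq0$. By (B2), the existence of~$\lambda$ is equivalent to the statement that $\ell$ has rank one.

The Casimir element in $\Sym^2\fg$ can be normalized to have the form $h^2+ef$, where $e,h,f$ is a basis of~$\fg$. Let $Q\in\bB^{\varphi=p^2}$ be its image under~$\ell$. By invariance,
\begin{equation}\label{casimir}
Q=\ell(\Ad(g)h)^2+\ell(\Ad(g)e)\,\ell(\Ad(g)f)\qquad\text{for all }g\in G.
\end{equation}
Suppose first that $Q=0$. Since $\theta_\varepsilon(\ell(e))=0$, we get $\theta_\varepsilon(\ell(h))=0$, and so $\ell(h)\in\bQ_p\ell(e)$ by~(B3). Since $\bB$ is a domain, \eqref{casimir} then gives $\ell(f)\in\bQ_p\ell(e)$, as required.

Suppose now that $Q\neq0$. The valuations $\log_\rho|\cdot|_\rho$ all restrict to the $p$-adic valuation on~$F$, so they take only finitely many values on an element that is algebraic over~$F$. By (B1) and the equation $\varphi Q=p^2Q$, they take infinitely many values on~$Q$. Hence $\Psi(Q)\neq0$.

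For $g\in G$, let $\chi_g$ be the composite of $\chi$ with conjugation by~$g$, and put $\varepsilon_g=\chi_g\langle e\rangle$. This is another $\Omega$-point of~$\mA$, with the same restriction to~$\kappa$, and $v(\varepsilon_g-1)=1$. By Proposition~\ref{finite} for~$\chi_g$, it maps $\mA'$ into the completed algebraic closure $\Omega_g$ of $k'((\varepsilon_g-1))$. Choose a $k'$-linear isometric isomorphism of fields $\iota:\Omega_g\to\Omega_0$ with $\iota(\varepsilon_g)=\varepsilon$. Then $\iota(\chi_g\langle h\rangle)\in\Sigma$. Moreover $\iota$ induces an $F$-linear isomorphism between the untilts of these two fields defined by $\varepsilon_g$ and by~$\varepsilon$. So Lemma~\ref{algebraic} shows that $\theta_{\varepsilon_g}(\ell(\Ad(g)h))^2$ is a root of~$\Psi$. As $\theta_{\varepsilon_g}$ kills $\ell(\Ad(g)e)$, it follows from \eqref{casimir} that
\[
\theta_{\varepsilon_g}(\Psi(Q))=0\qquad\text{for all }g\in G.
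\]
By (B4) there are only finitely many ideals $\ker\theta_{\varepsilon_g}$. There are infinitely many lines $\bQ_p\Ad(g)e$, so three distinct ones give the same ideal. By (B3), $\ell$ maps these three lines into a single line. Three distinct nilpotent lines span~$\fg$, so $\ell$ has rank one in this case too.

Formula \eqref{valuationlambda} follows from $v(\varepsilon-1)=1$. It implies that $\lambda(\fg_0)\subset\bZ_p$, because $\nu(\langle y\rangle-1)\geq1$ for $y\in\fg_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{localization}.}
The following observation will be used twice.

\begin{lemma}\label{orbits}
Let $\bZ_p$ act continuously on a profinite set~$\mathcal Y$. Let $D$ be a normed $E$-space of dimension~$d$ with a spectral measure on~$\mathcal Y$ such that $t^z\Res_Ut^{-z}=\Res_{z\cdot U}$ for $z\in\bZ_p$. Then the support is a union of at most $d$ orbits.
\end{lemma}
\begin{proof}
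The orbit space is profinite, so any $d+1$ orbits can be separated by disjoint invariant compact open sets. The corresponding idempotents are orthogonal. They are $E$-linear, since they are bounded and commute with~$t$. So one of them is zero.
\end{proof}

Let $V$ be a saturated $H$-module, and let $\bP^2$ be the set of two-dimensional subspaces of~$\fg$. By Proposition~\ref{rankone}, each point of $\mM(\mA(V))=\coprod_P\mM(\mA(V_P))$ determines a plane
\[
\ker\lambda=\{y\in\fg:\chi\langle y\rangle=1\}.
\]
This defines a map $\pi:\mM(\mA(V))\to\bP^2$. It is continuous: for $z\in\bQ_p$, formula \eqref{valuationlambda} gives $|\lambda(y)-z|^{-1}=v(\chi\langle y-ze\rangle-1)$, which is a continuous function of the point.
The group $H$ permutes the~$V_P$ and acts isometrically on $\mA(V)$ by conjugation, and $\pi$ is $H$-equivariant. The shift acts on the spectrum by $v\circ\chi\mapsto p^{-1}v\circ\chi\circ\phi$, and $\pi$ is invariant under this action because $\phi\langle y\rangle=\langle py\rangle$.

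Each $\mA(V_P)$ is a Banach algebra over $k((Y))$. By the Shilov idempotent theorem \cite[Theorem~7.4.1]{Ber}, every open and closed subset of $\mM(\mA(V))$ is the non-vanishing locus of a unique idempotent. For a compact open $U\subset\bP^2$, let $\Res_U$ be the idempotent attached to $\pi^{-1}(U)$. By uniqueness it is fixed by~$\phi$, so it is a bounded operator on~$V$ by Lemma~\ref{fixed}. We obtain an $H$-equivariant spectral measure on~$\bP^2$, whose support is the image of~$\pi$.

A plane that is not a Borel subalgebra is the orthogonal complement of a semisimple element for the Killing form. Its stabilizer in~$G$ has dimension one, so its $G$-orbit is open in~$\bP^2$ and is not a finite union of orbits of a one-parameter subgroup. Lemma~\ref{orbits}, applied to each~$V_P$, shows that no such plane lies in the support. We therefore have a spectral measure on $\{\fb_x:x\in\bP^1\}\cong\bP^1$, and it satisfies~(1).

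A map as in (2) can be regarded as a bounded operator on $V\oplus V'$. It preserves each $(V\oplus V')_P$ by Lemma~\ref{shrink}, and it commutes with all the $\langle y\rangle$. So it commutes with $\mA(V\oplus V')$, and hence with the spectral measure of $V\oplus V'$. The same applies to the projections onto $V$ and~$V'$. Restriction thus defines bounded homomorphisms from $\mA(V\oplus V')$ to $\mA(V)$ and $\mA(V')$ that preserve the $\langle y\rangle$. So the spectral measure of $V\oplus V'$ is the sum of those of $V$ and~$V'$. This proves~(2).

Now let $x$ and $e$ be as in Section~\ref{discs}. Suppose that $\bar e$ vanishes at~$P$. Then $w((u(1)-1)^j\mid V_P)\geq j+1$ for some~$j$, so $\nu(\langle e\rangle-1)>1$ in $\mA(V_P)$. By \eqref{valuationlambda}, $\lambda(e)$ is not a unit for any of the forms~$\lambda$ attached to points of $\mA(V_P)$. But $e$ generates $\fg_0/(\fg_0\cap\fb_{x'})$ for every $x'\in\Delta_x=u(\bZ_p)x$. Hence $V_P(\Delta_x)=0$. If $\bar e$ does not vanish at~$P$, then $V_P$ is a normed $E$-space of finite dimension, and $\Res_{\Delta_x}$ is $E$-linear by~(1). This proves~(3).

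Finally, for $P\in\Ch(V)$ the spectrum of $\mA(V_P)$ is not empty. Let $\fb_x$ be the image of one of its points. For $y\in\fg_0\cap\fb_x$ the element $\langle y\rangle-1$ is not invertible in $\mA(V_P)$, so $\bar y$ is not bijective on $\gr V_P$. Thus $\bar y$ vanishes at~$P$, which proves~(4).\qed

\section{The classification.}

\subsection{Actions on a disc.}
Fix $x\in\bP^1$ and use the notation of Section~\ref{discs}. Put $B=H_x$, and let $I=GB=u(\bZ_p)B$ be the stabilizer of $\Delta_x=\bZ_p$ in~$H$. It acts on~$\bZ_p$ by isometries of the form $z\mapsto(az+b)/(cz+1)$ with $a\in\bZ_p^\times$, $b\in\bZ_p$ and $c\in p\bZ_p$. For $g\in I$ and $i\in\bZ_p$ define $\beta(g,i)\in B$ by
\[
g\,u(i)=u(gi)\,\beta(g,i).
\]
Then $\beta(gg',i)=\beta(g,g'i)\beta(g',i)$. For $\delta\in p^n\bZ_p$ we have
\begin{equation}\label{taylor}
\beta(g,i+\delta)\equiv\beta(g,i)\bmod G_n,\qquad
g(i+\delta)\equiv gi+\alpha(\beta(g,i))\,\delta\bmod p^{2n}.
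\end{equation}
The first congruence holds because $u(p^n\bZ_p)$ lies in the normal subgroup~$G_n$. The second is Taylor's formula.

\begin{defn}
A \emph{geometric action} on a stratified module~$D$ is a continuous action~$A$ of~$I$ by bounded $k$-linear operators such that $A(u(z))=t^z$ and $A(g)\Res_U=\Res_{gU}A(g)$ for all compact open $U\subset\bZ_p$.
\end{defn}

\begin{pp}\label{local}
Let $D$ be a stratified module. The relation
\begin{equation}\label{tangent}
A(b)\equiv_n\rho(b)\qquad(b\in B)
\end{equation}
is a bijection between geometric actions~$A$ on~$D$ and actions $\rho$ that make $D$ an object of $\Strat(B)$. A morphism of stratified modules commutes with the geometric actions if and only if it commutes with the corresponding semilinear actions.
\end{pp}
\begin{proof}
We may assume that $D$ has rank $d\geq1$. Fix a norm on~$D$. Let $\tau$ be either a semilinear action~$\rho$ or the restriction to~$B$ of a geometric action~$A$. In both cases the operators $\tau(b)$ are uniformly bounded and preserve every~$D_n$, and there is $m_1$ such that $w(\tau(b)-1)>0$ for $b\in B\cap G_{m_1}$. In both cases a nontrivial element of $B\cap G_{m_1}$ that fixes~$\infty$ acts by a semilinear isometry. So \eqref{bounded} holds by Proposition~\ref{resbound}, and Lemma~\ref{riemann} is available.

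For $m\geq m_1$, every element of $B\cap G_m$ is a $p^{m-m_1}$-th power in $B\cap G_{m_1}$. Lemma~\ref{pigeonhole} gives
\begin{equation}\label{estimate}
w(\tau(b)-1\mid D_n)\geq\lfloor p^{m-m_1}/d\rfloor\,p^n\qquad(b\in B\cap G_m,\ n\geq0).
\end{equation}
In particular $\tau(b)\equiv_n\tau(b')$ if $b\equiv b'$ modulo~$G_n$. We also have $t^z\equiv_nt^{z'}$ if $z\equiv z'$ modulo~$p^{2n}$.

Suppose that $\rho$ is given, and let $g\in I$. By semilinearity and \eqref{taylor}, the operators $T_i=t^{gi}\rho(\beta(g,i))$ satisfy the hypothesis of Lemma~\ref{riemann}, uniformly in~$g$. So there is a unique bounded $A(g)$ with
\begin{equation}\label{defA}
A(g)t^i\equiv_nt^{gi}\rho(\beta(g,i))\qquad(i\in\bZ_p).
\end{equation}
Uniqueness shows that $A(u(z))=t^z$. It also shows that $A$ is an action, since
\[
A(g)A(g')t^i\equiv_nA(g)t^{g'i}\rho(\beta(g',i))\equiv_nt^{gg'i}\rho(\beta(gg',i)).
\]
The Riemann sums $R_n$ are continuous in~$g$, and they satisfy $R_n\Res_U=\Res_{gU}R_n$ for large~$n$. So $A$ is a geometric action. Taking $i=0$ in \eqref{defA} gives \eqref{tangent}.

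Suppose that $A$ is given, and let $b\in B$. For $\delta\in p^n\bZ_p$ we have, by \eqref{taylor},
\[
A(b)t^\delta=t^{b\delta}A(\beta(b,\delta))\equiv_nt^{\alpha(b)\delta}A(b).
\]
So Lemma~\ref{riemann} applies to $T_i=t^{\alpha(b)i}A(b)$, and there is a unique bounded $\rho(b)$ with
\begin{equation}\label{defrho}
\rho(b)t^i\equiv_nt^{\alpha(b)i}A(b)\qquad(i\in\bZ_p).
\end{equation}
Uniqueness shows as before that $\rho$ is an action, and also that $\rho(b)t^z=t^{\alpha(b)z}\rho(b)$. Since $\rho(b)$ is bounded, it is therefore semilinear. The Riemann sums $R_n$ are continuous in~$b$, and they preserve $D_j$ for $n\geq j$. So $(D,\rho)$ is an object of $\Strat(B)$, and \eqref{tangent} holds.

If $A$ and $\rho$ satisfy \eqref{tangent}, then they satisfy both \eqref{defA} and \eqref{defrho}, because $A(g)t^i=t^{gi}A(\beta(g,i))$ and $\rho(b)t^i=t^{\alpha(b)i}\rho(b)$. So each of them determines the other. The last assertion follows from the description of each action as a limit of Riemann sums formed from the other.
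\end{proof}

\subsection{Proof of Theorem~\ref{main}.}
Let $V$ be a saturated $H$-module and let $x$ be one of the~$x_j$. By Theorem~\ref{localization}, the space $D=V(\Delta_x)$ is finite-dimensional over~$E$. The subspaces $D_n=V(p^n\bZ_p)$ are cut out by idempotents that commute with $t^{p^n}$, and $D=\bigoplus_{i\bmod p^n}t^iD_n$. So $D$ is a stratified module, and the action of~$I$ on it is geometric. Proposition~\ref{local} turns it into an object of $\Strat(H_x)$. Together with Proposition~\ref{saturation}, this defines the functor of Theorem~\ref{main}.

\subsubsection{Full faithfulness.}
Since $G$ is normal in~$H$, its orbits partition~$\bP^1$ into $H$-translates of the discs~$\Delta_{x_j}$. Hence
\begin{equation}\label{induced}
V=\bigoplus_j\Ind_{I_j}^HV(\Delta_{x_j}),
\end{equation}
where $I_j$ is the stabilizer of $\Delta_{x_j}$. By Theorem~\ref{localization}(2), a morphism $V\to V'$ is the same as a family of bounded $I_j$-linear maps $V(\Delta_{x_j})\to V'(\Delta_{x_j})$ that commute with the spectral measures. These are exactly the morphisms of stratified modules that commute with the geometric actions. So the functor is fully faithful by Proposition~\ref{local}.

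\subsubsection{Essential surjectivity.}
Let $D\in\Strat(B)$ have rank $d\geq1$, where $B=H_x$. Let $A$ be the corresponding geometric action, and put $V=\Ind_I^HD$. We first show that $V$ is saturated.

Let $w$ and $m_1$ be as in \eqref{estimate} for $\tau=A|_B$. Choose $j$ with $p^{j-m_1}\geq2d$, and put
\[
w'(z)=\min_iw(\Res_{i+p^j\bZ_p}z).
\]
This is a norm on~$D$ as an $E_j$-space, so it is equivalent to~$w$. Let $g\in G_j$. For $i\in\bZ_p$ we have $gi-i\in p^j\bZ_p$ and $\beta(g,i)\in B\cap G_j$. By \eqref{estimate} and the choice of~$j$, the operator
\[
t^{-i}(A(g)-1)t^i=t^{gi-i}A(\beta(g,i))-1
\]
preserves $D_j$ and has valuation at least $p^j$ on it. Hence $w'(A(g)-1)\geq p^j$. The element $u(p^j)-1$ acts by~$X^{p^j}$, which is bijective and raises $w'$ by exactly~$p^j$. So $(D,\lfloor w'/p^j\rfloor)$ is a saturated $G_j$-module. The same then holds for its $H$-conjugates, and for their direct sum~$V$. By Lemma~\ref{shrink}, $V$ is a saturated $H$-module for a valuation whose restriction to~$D$ is equivalent to~$w$.

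It remains to identify the spectral measure $\Res^V$ that Theorem~\ref{localization} attaches to~$V$. The projection of~$V$ onto~$D$ commutes with~$G$, and each projection $\Res_U$ of the stratified module~$D$ commutes with an open subgroup. By Theorem~\ref{localization}(2), $\Res^V$ preserves $D$ and commutes with the $\Res_U$. The two measures therefore define a $G$-equivariant spectral measure on $\Delta_x\times\bP^1$, acting on~$D$. The $G$-orbit of a point outside the diagonal is open, so it is not a finite union of $u(\bZ_p)$-orbits. By Lemma~\ref{orbits}, the support lies in the diagonal. This means that $\Res^V_U$ restricts to $\Res_{U\cap\Delta_x}$ on~$D$.

By $H$-equivariance, $\Res^V$ is supported on the orbit~$Hx$, and $V(\Delta_x)=D$ with its given stratification and geometric action. So the functor sends $V$ to the object whose component at~$x$ is~$D$ and whose other components vanish. This completes the proof of Theorem~\ref{main}.\qed

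\subsection{Proof of Corollary~\ref{uniserial}.}
The equivalence preserves central characters, by \eqref{tangent}. The irreducible smooth representations of $B(\bZ_p)/Z_1$ are the characters of $\bF_p^\times\times\bF_p^\times$. Those with central character~$\zeta$ have the form $\psi\bar\alpha^j$ with $j\in\bZ/(p-1)\bZ$, where $\psi$ is a fixed one among them. By Proposition~\ref{simple}, every simple object with central character~$\zeta$ corresponds to $L_s\otimes\psi$ for a unique $s\in\bZ_p/(p-1)\bZ$. We take $s/(p-1)\in\bZ_p/\bZ$ as its parameter. This proves~(1).

Now let $H=\Iw/Z_1$. By Theorem~\ref{main} the objects of $\mC(H)$ have finite length. So a module of dimension one has a finite filtration whose graded pieces are finite-dimensional or are lattices in simple saturated $H$-modules. It suffices to prove that such a lattice is free of rank one over the Iwasawa algebra of one of the two unipotent subgroups. Indeed, that algebra is a discrete valuation ring, so the submodules of the lattice are then totally ordered.

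In the standard coordinate, the orbits of~$H$ on~$\bP^1$ are $\bZ_p$ and its complement. The matrix $\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$ normalizes~$H$, and it exchanges both the two orbits and the two unipotent subgroups. So it suffices to treat a simple module~$V$ supported on the orbit of $x=0$.
Let $e_0,h_0,f_0$ be the standard basis of~$\fg$. For $c$ large we can take for~$\fg_0$ the $H$-stable lattice with basis $p^ce_0,\,p^{c+1}h_0,\,p^{c+1}f_0$. It is spanned by the nilpotent elements $p^ce_0$, $p^{c+1}f_0$ and $p^c(e_0+ph_0-p^2f_0)$, and we can take $e=p^ce_0$.

The irreducible smooth representations of~$H_x$ are characters, so $V(\Delta_x)$ has rank one by Proposition~\ref{simple}. Let $N_0\cong\bZ_p$ be the upper unipotent subgroup of~$H$. We have $H=N_0I$ and $N_0\cap I=u(\bZ_p)$. By \eqref{induced}, $V$ is one-dimensional over the fraction field of $k[[N_0]]$. Its $H$-stable lattices are therefore free of rank one over $k[[N_0]]$, which proves~(2).\qed

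\subsection{Proof of Corollary~\ref{inertia}.}
Let $I'\subset I_{\bQ_p}$ be the kernel of the cyclotomic character. By the theory of the field of norms \cite{Win}, the group $I_{\bQ_p}$ acts on a separable closure $E^{\mathrm{sep}}$ of $E=\overline{\bF}_p((X))$. This action extends that of $I_{\bQ_p}/I'=\bZ_p^\times$ on~$E$, and it identifies $I'$ with $\Gal(E^{\mathrm{sep}}/E)$. For a representation $W$ of $I_{\bQ_p}$ put
\[
D(W)_n=\bigl((E^{\mathrm{sep}})^{p^n}\otimes_kW\bigr)^{I'}.
\]
The field $(E^{\mathrm{sep}})^{p^n}$ is a separable closure of~$E_n$. By Galois descent, $W\mapsto D(W)$ is an exact functor to $\Strat(\bZ_p^\times)$ that preserves dimensions, tensor products and duals.

Let $E'/E$ be a finite Galois extension that splits $W|_{I'}$. Since $E'$ is a field of Laurent series over~$k$, we have $\bigcap_nE'^{p^n}=k$. Hence $\bigcap_nD(W)_n=W^{I'}$, and the $\bZ_p^\times$-invariants of this space are $W^{I_{\bQ_p}}$. Applied to $W=\Hom_k(W_1,W_2)$, this says that the functor is fully faithful. We now let $B(\bZ_p)/Z_1$ act on $D(W)$ through the surjective character~$\alpha$, twist by~$\psi$, and apply Theorem~\ref{main}. This gives the required functor.

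The objects of rank one of $\Strat(\bZ_p^\times)$ form a group under tensor product, which our parameter identifies with $\bZ_p/\bZ$. We obtain an injective homomorphism from the group of characters of $I_{\bQ_p}$ to the torsion subgroup of $\bZ_p/\bZ$. Both groups are isomorphic to $\bigoplus_{q\neq p}\bQ_q/\bZ_q$, where $q$ runs over the primes other than~$p$, so this homomorphism is bijective.\qed

\end{document}
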